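\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bL}{\mathbf L}
\newcommand{\FZ}{\mathrm{FZ}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{The rank of Faber's intersection matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Faber and Zagier conjectured a formula for the rank of the pairing
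$R^k(\sM_g)\times R^{g-2-k}(\sM_g)\to\Q$ in degrees $k\le (g-2)/2$.
We prove it for $k\le(3g-8)/7$, where we show that the Faber--Zagier
relations are a basis of the kernel. For $k\le(7/15-\epsilon)g$ we show
that the kernel has the conjectured dimension asymptotically. We also
prove a positivity conjecture of Liu and Xu.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sM_g$ be the moduli space of smooth complex curves of genus $g\ge2$,
with universal curve $\pi:\mathcal C_g\to\sM_g$. The classes
$$\kappa_i=\pi_*\big(c_1(\omega_\pi)^{i+1}\big),\qquad \kappa_0=2g-2,$$
generate a subring $R^*(\sM_g)$ of the rational Chow ring, the tautological
ring. It is a quotient of the graded polynomial ring
$S=\Q[\kappa_1,\kappa_2,\dots]$. We have $\dim S_k=p(k)$, the number of
partitions of $k$.

\subsection{Faber's pairing}
By theorems of Looijenga \cite{Lo} and Faber \cite{Fa1}, the group
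$R^{g-2}(\sM_g)$ is one-dimensional and spanned by $\kappa_{g-2}$. For
positive integers $d_j$ with sum $g-2$ one has
\begin{equation}\label{eqfaber}
\sum_{\varpi\in \mathfrak S_n}\kappa_\varpi
=\frac{(2g-3+n)!}{(2g-2)!!\prod_{j=1}^n(2d_j+1)!!}\,\kappa_{g-2},
\end{equation}
where $\kappa_\varpi$ is the product, over the cycles $c$ of $\varpi$, of the
classes $\kappa_{\sum_{j\in c}d_j}$. This was conjectured by Faber and has
several proofs \cite{GP,Gi,LX1,BS}.

Formula \eqref{eqfaber} determines the matrix $V_g^k$ of the pairing
$$S_k\times S_{g-2-k}\longrightarrow R^{g-2}(\sM_g)\cong\Q ,$$
which Liu and Xu \cite{LX2} call the Faber intersection matrix. Let
$K_g^k\subset S_k$ be its kernel, so that $\rank V_g^k=p(k)-\dim K_g^k$.
Every relation in $R^k(\sM_g)$ lies in $K_g^k$. Faber conjectured the
converse and verified it for $g\le23$. Pixton \cite{Pi} recently showed that
it fails for $g=25$, in degree $12=(g-1)/2$. He also notes that computations
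reveal no candidate for a counterexample in degrees below $(g-1)/2$.

\subsection{The conjecture of Faber and Zagier}
Put
\begin{gather*}
A(t)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}t^i,\qquad
B(t)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\,\frac{6i+1}{6i-1}t^i,\\
\Psi=(1+tp_3+t^2p_6+\cdots)A+(p_1+tp_4+t^2p_7+\cdots)B .
\end{gather*}
Call a partition $\sigma$ \emph{admissible} for $(g,k)$ if it has no part
congruent to $2$ modulo $3$, and $3k-g-1-|\sigma|$ is even and nonnegative.
Pandharipande and Pixton \cite{PP} proved that for admissible $\sigma$ the
\emph{Faber--Zagier relation}
$$R_\sigma=[t^kp^\sigma]\exp\Big(-\sum_{r\ge0}\kappa_rt^r\,[t^r]\log\Psi\Big)\in S_k$$
vanishes in $R^k(\sM_g)$. Let $\FZ_g^k\subset K_g^k$ be the span of these
relations. There are $a(3k-g-1)$ admissible partitions, where $a(n)$ is the
number of partitions of $n$ with no part in $\{5,8,11,\dots\}$. We set
$a(n)=p(n)=0$ for $n<0$.

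\begin{conjecture}[Faber--Zagier; see \cite{Fa1,Fa2,Yi}]\label{conj}
If $2k\le g-2$, then $\dim K_g^k=a(3k-g-1)$.
\end{conjecture}

Since $V_g^{g-2-k}$ is the transpose of $V_g^k$, this would give the rank in
every degree. The published evidence known to us is computational. Liu and Xu
\cite{LX2} computed the ranks for $g\le36$, and their table agrees with the
conjecture (their $a(s)$ is our $a(s-1)$).

Our main results are the following two theorems.

\begin{theorem}\label{exact}
Let $0\le 7k\le3g-8$. Then the Faber--Zagier relations form a basis of
$K_g^k$. Hence
$$\rank V_g^k=\dim R^k(\sM_g)=p(k)-a(3k-g-1),$$
and every nonzero class in $R^k(\sM_g)$ pairs nontrivially with
$R^{g-2-k}(\sM_g)$.
\end{theorem}

\begin{theorem}\label{asym}
For $0\le 2k\le g-2$, the nonnegative integers
$$\dim K_g^k-\dim\FZ_g^k\qquad\text{and}\qquad a(3k-g-1)-\dim\FZ_g^k$$
are $O\big(g^5\,p(7k-3g+7)\big)$, with an absolute implied constant.
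Consequently, for each $\epsilon>0$ there is $\delta>0$ such that
$$\dim K_g^k=a(3k-g-1)\big(1+O_\epsilon(e^{-\delta\sqrt g})\big)$$
for all such $k$ with $k\le(7/15-\epsilon)g$.
\end{theorem}

We do not prove Conjecture \ref{conj} in full. For $(3g-8)/7<k\le(g-2)/2$ our
only general result is the estimate of Theorem \ref{asym}.

In Section \ref{secmatrix} we write the entries of $V_g^k$ as residues. In
Section \ref{secpfaff} a nonlinear change of variables identifies the dual of
$K_g^k$ with a space of $1$-forms modulo exact forms and one explicit family of
quadratic relations. In Section \ref{secfz} we invert one variable and show
that exactly the Faber--Zagier relations remain. In Section \ref{secproof} we
bound the effect of this localization.

Residues were used for the special case $\kappa_1^{g-2}$ by Zhou; see
\cite{LX2}. Our change of variables is built from a hypergeometric series of
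the $4$-spin theory \cite{PPZ2}. The localization was suggested by the role
of the $A_2$ singularity in \cite{PPZ1}. No result of these two papers is
used in the proofs.

In the last section we settle the conjecture made in \cite[Section 3]{LX2} on
the signs of the constants in the recursions for top intersections. Their
definitions are recalled there.

\begin{theorem}\label{positive}
The constants $\beta_\bL$ and $\gamma_\bL$ are positive for all $\bL$. The
constants $C_\bL$ and $D_{g,\bL}$ are positive for all $\bL\neq0$ and $g\ge3$.
\end{theorem}

\section{The Faber intersection matrix}\label{secmatrix}

Fix $0\le k\le g-2$ and put $N=2g-2$. We write $(u)_i=u(u+1)\cdots(u+i-1)$.
For a series $T=\sum_{i\ge0}T_it^i$ with $T_0$ invertible, define
$$e(T)=T_0^{-N}\exp\Big(-\sum_{r\ge1}\kappa_r\,[t^r]\log(T/T_0)\Big).$$
Then $e(TT')=e(T)e(T')$ and $R_\sigma=[p^\sigma]\,e(\Psi)_k$, where the
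subscript denotes the component in $S_k$.

Give $T_i$ weight $i$. Let $P_{g,k}\subset\Q[T_0^{\pm1},T_1,T_2,\dots]$ be the
subspace of degree $-N$ and weight $k$. The coefficients of $\log(T/T_0)$
freely generate $\Q[T_1/T_0,T_2/T_0,\dots]$. So
$\lambda\mapsto\lambda(e(T)_k)$ is an isomorphism
$$S_k^*\cong P_{g,k}.$$
Under it, $R_\sigma$ is the functional $F\mapsto[p^\sigma]F(\Psi)$ on
$P_{g,k}$.

For $j\ge0$ put
\begin{equation}\label{eqcurve}
Y_j(x)=\sum_{i\ge0}\frac{T_i\,x^{i+j+1/2}}{(3/2)_{i+j}},
\qquad\text{so that}\qquad \frac{dY_{j+1}}{dx}=Y_j .
\end{equation}
For a partition $\nu$ of length $\ell(\nu)$, let $Y_\nu=\prod_iY_{\nu_i}$.

\begin{lemma}\label{residue}
The dual of $K_g^k$ is the quotient of $P_{g,k}$ by the span of
$$\Res_{x=0}Y_\nu\,Y_0^{-N-\ell(\nu)}dx,\qquad|\nu|=g-2-k.$$
\end{lemma}

\begin{proof}
For $T_0=1$, the exponential formula for permutations gives, as in \cite{KMZ},
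$$e(T)=\sum_{n\ge0}\frac{(-1)^n}{n!}\sum_{d_1,\dots,d_n\ge1}
T_{d_1}\cdots T_{d_n}\sum_{\varpi\in\mathfrak S_n}\kappa_\varpi .$$
By \eqref{eqfaber} and the binomial theorem, the class of $e(T)_{g-2}$ is
$$\frac{(N-1)!}{N!!}\,[x^{g-2}]\Big(\sum_{i\ge0}\frac{T_ix^i}{(2i+1)!!}\Big)^{-N}\kappa_{g-2}.$$
By homogeneity this holds for any $T_0$. Since $(2i+1)!!=2^i(3/2)_i$, we may
normalize the isomorphism $\langle\,\cdot\,\rangle:R^{g-2}(\sM_g)\to\Q$ so that
$\langle e(T)_{g-2}\rangle=\Res Y_0^{-N}dx$. Replacing $T$ by $TT'$, with
$T'_0=1$, we get
$$\big\langle(e(T)e(T'))_{g-2}\big\rangle=\Res\Big(Y_0+\sum_{j\ge1}T_j'Y_j\Big)^{-N}dx .$$
The coefficients of the monomials $T'_\nu$ in $e(T')$, for $|\nu|=g-2-k$, form
a basis of $S_{g-2-k}$. Extracting them shows that the stated residues span the
image of $S_{g-2-k}$ in $S_k^*$. The annihilator of this image is $K_g^k$.
\end{proof}

\section{A quadratic Pfaffian system}\label{secpfaff}

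Regard the $Y_j$ as independent variables, and \eqref{eqcurve} as a curve in
the space with these coordinates. Define new coordinates $f_0,f_1,\dots$ by
\begin{gather*}
\Phi(\zeta)=\sum_{j\ge0}E_jY_j\zeta^j,\qquad E_j=\frac{(1/4)_j(3/4)_j}{j!},\\
z=\zeta\,\Phi(\zeta)^4,\qquad \Phi(\zeta)^2=\varphi(z)=\sum_{i\ge0}f_iz^i .
\end{gather*}
Then $f_0=Y_0^2$. For $i\ge1$, the function $Y_0^{4i-2}f_i$ is $2E_iY_i/Y_0$
plus a polynomial in the $Y_j/Y_0$ with $j<i$. For example,
$f_1=3Y_1/(8Y_0^3)$. Put
$$\sO=\Q[f_0,f_1,\dots],\qquad\Omega=\bigoplus_{i\ge0}\sO\,df_i .$$
Thus $\sO[f_0^{-1}]=\Q[Y_0^{\pm2},Y_1/Y_0,Y_2/Y_0,\dots]$.

Give $f_i$ and $df_i$ \emph{degree} $1$ and \emph{index} $i$. As a function of
the $Y_j$, the coordinate $f_i$ is homogeneous of degree $2-4i$, and has index
$i$ if $Y_j$ is given index $j$. With $dx=dY_1/Y_0$, the forms in Lemma
\ref{residue} therefore have
\begin{equation}\label{eqbideg}
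\text{degree } g-1-2k,\qquad\text{index } g-1-k .
\end{equation}
We call this \emph{the bidegree of $(g,k)$}.

Define
$$\theta_n=\sum_{i+j=n}c_{ij}\,f_i\,df_j\in\Omega,\qquad c_{ij}=\frac{2j-i}{4j-1}.$$
Note that $c_{1j}$ and $c_{3j}$ never vanish, and that $c_{2j}=0$ only for
$j=1$.

We will use the following identities twice. Suppose the $f_i$ depend on a
parameter, and denote the derivative at fixed $z$ by a dot. Put
$\vartheta=z\,\partial_z$ and
$$v=\varphi^{-1/2}\sum_{j\ge0}\frac{\dot f_jz^j}{4j-1},\qquad
\zeta=z\varphi^{-2},\qquad
J=\frac{\vartheta\zeta}{\zeta}=1-\frac{2\vartheta\varphi}{\varphi}.$$
Write $\dot\theta_n=\sum_{i+j=n} c_{ij}f_i\dot f_j$. The Leibniz rule gives
\begin{equation}\label{eqid}
\begin{aligned}
\dot\varphi&=(4\vartheta-1)(\varphi^{1/2}v)=\varphi^{1/2}(4\vartheta v-Jv),\\
\sum_n\dot\theta_nz^n&=2\varphi\,\vartheta(\varphi^{1/2}v)-\varphi^{1/2}v\,\vartheta\varphi
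=2\varphi^{3/2}\vartheta v .
\end{aligned}
\end{equation}

\begin{lemma}\label{pfaff}
On the curve \eqref{eqcurve} we have $\theta_1=dx/4$ and $\theta_n=0$ for
$n\ge2$.
\end{lemma}

\begin{proof}
Take $x$ as the parameter. Let $\Phi_x$ be the derivative at fixed $\zeta$, and
let $D=\zeta\partial_\zeta$, so that $\vartheta=JD$. Differentiating
$\varphi(\zeta\Phi^4)=\Phi^2$ gives $\dot\varphi=2J\Phi\Phi_x$. The first
identity in \eqref{eqid} then says $(4D-1)v=2\Phi_x$. Since
$16jE_j=(4j-1)(4j-3)E_{j-1}$,
$$Dv=\sum_{j\ge1}\frac{2jE_j}{4j-1}Y_{j-1}\zeta^j
=\frac\zeta8(4D+1)\Phi=\frac{\zeta\Phi}{8}\,\frac{Dz}{z}=\frac{\zeta\Phi}{8J}.$$
The second identity gives $\sum_n\dot\theta_nz^n=2\Phi^3JDv=z/4$.
\end{proof}

\begin{lemma}\label{initial}
On the curve \eqref{eqcurve} each $f_i$ is a power series in $x$. The values
$\varepsilon_i=f_i|_{x=0}$, for $i\ge1$, are algebraically independent, and
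$$\Q[\varepsilon_1^{\pm1},\varepsilon_2,\varepsilon_3,\dots]
=\Q[T_0^{\pm2},T_1/T_0,T_2/T_0,\dots].$$
\end{lemma}

\begin{proof}
Use $w=f_0=T_0^2x+\cdots$ as the local coordinate. The series $f_1$ is regular,
with $\varepsilon_1=1/(4T_0^2)$. For $n\ge2$, the equation $\theta_n=0$
expresses
$$\frac{2n}{4n-1}\,w\frac{df_n}{dw}+nf_n$$
through $f_1,\dots,f_{n-1}$ and their derivatives. This operator multiplies
$w^r$ by a nonzero number for every integer $r$. By induction, $f_n$ is
regular.

Write $f_i=\sum_rf_{i,r}w^r$. For $j\geq 1$, the coefficient of $w^rdw$ in
$\theta_{j+1}$ is $(r+1)c_{1j}\varepsilon_1f_{j,r+1}$ plus a polynomial in the
$f_{i,r'}$ with $r'\le r$ and the $f_{i,r+1}$ with $i<j$. So all $f_{i,r}$ lie
in $\Q[\varepsilon_1^{\pm1},\varepsilon_2,\dots]$. As $dx=4\theta_1$, so do the
coefficients of $x(w)$ and of its inverse $w(x)=Y_0^2$. This proves the
equality of rings.

Finally, $\varepsilon_i$ has degree $2-4i$ and weight $i-1$ in the $T_j$. In
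each even degree and each weight $r$ there are $p(r)$ monomials in
$\varepsilon_1^{\pm1},\varepsilon_2,\dots$, and they span a space of dimension
$p(r)$. So they are independent.
\end{proof}

In particular, $\varepsilon_2$ is a nonzero multiple of $T_1T_0^{-7}$.

Let
$$H=\sO[f_0^{-1},f_1^{-1}]\big/\big(\sO[f_0^{-1}]+\sO[f_1^{-1}]\big),\qquad
H'=H[f_2^{-1}],\qquad H''=H'/H .$$
These modules have bases of monomials in which $f_0,f_1$ have negative
exponents and $f_3,f_4,\dots$ have nonnegative exponents. The exponent of $f_2$
is nonnegative, arbitrary, or negative, respectively. In the bidegree of
$(g,k)$, consider the map
\begin{equation}\label{eqcomplex}
H\oplus\bigoplus_{n\ge2}H\longrightarrow H\otimes_\sO\Omega,\qquad
(h,h_2,h_3,\dots)\longmapsto dh-\sum_{n\ge2}h_n\theta_n .
\end{equation}
Here $h$ and each $h_n\theta_n$ have bidegree \eqref{eqbideg}. Let $Z$ be the
kernel and $Q$ the cokernel. Define $Z',Q'$ and $Z'',Q''$ in the same way from
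$H'$ and $H''$.

It is convenient to put $\ex_r=\text{index}-r\cdot\text{degree}$, so that
$\ex_r(f_i)=i-r$. In the bidegree of $(g,k)$,
\begin{equation}\label{eqexcess}
\ex_2=3k-g+1,\qquad\ex_3=5k-2g+2,\qquad\ex_4=7k-3g+3 .
\end{equation}
Each of $f_0^{-1},f_1^{-1},f_3,f_4,\dots$ has positive $\ex_2$, so all the
spaces just defined are finite-dimensional.

\begin{proposition}\label{model}
The residue along the curve \eqref{eqcurve} induces an isomorphism
$Q\cong(K_g^k)^*$.
\end{proposition}

\begin{proof}
Let $I\subset\Omega[f_0^{-1},f_1^{-1}]$ be the submodule generated by the
$\theta_n$ with $n\ge2$. The map
$$\Res:\Omega[f_0^{-1},f_1^{-1}]\longrightarrow\Q[\varepsilon_1^{\pm1},\varepsilon_2,\dots]$$
kills $I$, exact forms and $\Omega[f_1^{-1}]$. We claim that these span its
kernel.

Modulo $f_0$, the form $\theta_{j+1}$ expresses $df_j$ through
$df_0,\dots,df_{j-1}$ for each $j\geq 1$, because $c_{1j}f_1$ is invertible. So
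a form with a pole of order $r\geq 1$ along $f_0=0$ is congruent, modulo $I$
and lower order poles, to $uf_0^{-r}df_0$ with
$u\in\Q[f_1^{\pm1},f_2,\dots]$. If $r\ge2$, this is exact modulo lower order
poles. If $r=1$, its residue is $u(\varepsilon)$. By Lemma \ref{initial}, this
proves the claim, and shows that the forms in the bidegree of $(g,k)$ map onto
$P_{g,k}$.

It remains to see that, in this bidegree, the residues of $\Omega[f_0^{-1}]$
span the same space as those in Lemma \ref{residue}. On the curve, such a form
is a combination of forms $Y_\nu Y_0^{-N-\ell(\nu)}dx$ and
$Y_\nu Y_0^{-N-\ell(\nu)-1}dY_0$. Since $N>0$, integration by parts turns the
second kind into the first.
\end{proof}

\begin{example}
Take $g=5$ and $k=2$. The target of \eqref{eqcomplex} has the basis
$$\frac{f_2^2\,df_0}{f_0f_1^2},\qquad\frac{f_2\,df_1}{f_0f_1},\qquad\frac{f_3\,df_0}{f_0f_1}.$$
The image is spanned by the two independent forms $f_2\theta_2/(f_0f_1^2)$ and
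$\theta_3/(f_0f_1)$. So $\dim K_5^2=1$, in agreement with the single relation
between $\kappa_1^2$ and $\kappa_2$ on $\sM_5$ \cite{Fa1}.
\end{example}

\section{The Faber--Zagier relations}\label{secfz}

In this section we compute $Q'$. Let
$$\widehat\sO=\Q[f_2^{\pm1},f_3,f_4,\dots][[f_0,f_1]],\qquad\fm=(f_0,f_1).$$
Then $H'$ is the local cohomology module $H^2_\fm(\widehat\sO)$. The ring
$\widehat\sO$ and its continuous derivations act on it.

Modulo $\fm$ we have $\theta_2\equiv2f_2\,df_0$. For $j\ge2$, the form
$\theta_{j+2}$ is congruent to $c_{2j}f_2\,df_j$ plus a combination of
$df_0,\dots,df_{j-1}$. So, once $f_2$ is inverted,
\begin{equation}\label{eqbasis}
df_1,\ \theta_2,\ \theta_4,\ \theta_5,\ \theta_6,\ \dots
\end{equation}
is a basis of $\Omega$ modulo $\fm$, and hence modulo every power of $\fm$.
Let $\xi$ and $\eta$ be the derivations of $\widehat\sO$ dual to $df_1$ and
$\theta_2$ in this basis. Put
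$$\chi=\theta_3(\xi),\qquad\rho=\theta_3(\eta).$$
All these objects are bihomogeneous. By \eqref{eqbasis}, $Q'$ is the part of
\begin{equation}\label{eqlocal}
\big(H'/(\chi H'+\xi H')\big)\,df_1
\end{equation}
in the bidegree of $(g,k)$.

\begin{proposition}\label{upper}
We have $\dim Q'\le a(3k-g-1)$.
\end{proposition}

\begin{proof}
Put $\tau=f_1$, so that $\xi\tau=1$. For $i\ne1$ let
$$u_i=\sum_{r\ge0}\frac{(-\tau)^r}{r!}\,\xi^r(f_i).$$
Then $\xi u_i=0$, $u_i\equiv f_i\pmod\tau$, and $u_i$ has the bidegree of
$f_i$. Thus
$$\widehat\sO=\Lambda[[u_0,\tau]],\qquad\Lambda=\Q[u_2^{\pm1},u_3,\dots],\qquad
\fm=(u_0,\tau),\qquad\xi=\partial_\tau .$$
Computing local cohomology in these coordinates gives
$$H'/\xi H'=\bigoplus_{r\ge1}\Lambda\,u_0^{-r}\tau^{-1}.$$
Write $\chi=\sum_i\chi_i\tau^i$ with $\chi_i\in\Lambda[[u_0]]$. The image of
$\chi H'$ contains all multiples of each $\chi_i$. Let $\bar\Lambda$ be the
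quotient of $\Lambda$ by the elements $\chi_i|_{u_0=0}$. If we filter
\eqref{eqlocal} by $r$, the associated graded space is a quotient of
\begin{equation}\label{eqgraded}
\bigoplus_{r\ge1}\bar\Lambda\,u_0^{-r}\,\frac{d\tau}{\tau}.
\end{equation}

We now find relations in $\bar\Lambda$. Map $\widehat\sO$ to
$\bar\Lambda[[\tau]]$ by setting $u_0=0$. The $f_i$ become series in $\tau$
with $\dot\theta_n=0$ for all $n\ge2$, including $n=3$. From
$$\dot\theta_2=2f_2\dot f_0+\tfrac13\tau+\tfrac47f_0\dot f_2=0$$
and $f_0(0)=0$ we get $f_0=-\tau^2/(12u_2)+O(\tau^3)$. Hence
$$\dot\theta_1=\tfrac23f_0+\tau\dot f_0=-\frac{2\tau^2}{9u_2}+O(\tau^3)$$
is not a zero divisor.

Adjoin a square root of $u_2$ to $\bar\Lambda$. Since $f_0$ and $f_1$ vanish at
$\tau=0$, we can expand
$$\varphi^{1/2}=z\,(f_0z^{-2}+f_1z^{-1}+f_2+f_3z+\cdots)^{1/2}$$
as an invertible power series in $\tau$ whose coefficients are Laurent series
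in $z$. Let $\CT$ denote the constant term in $z$, and put
$$q_l=\CT\big(\zeta^{l+1}\varphi^{1/2}\big)=\CT\big(z^{l+1}\varphi^{-2l-3/2}\big),\qquad l\ge0 .$$
The second identity in \eqref{eqid} reads
$2\vartheta v=\dot\theta_1\zeta\varphi^{1/2}$. Taking constant terms gives
$\dot\theta_1q_0=0$, so $q_0=0$. The first identity and integration by parts
give
\begin{align*}
\dot q_l&=-\big(2l+\tfrac32\big)\CT\big(\zeta^{l+1}(4\vartheta v-Jv)\big)\\
&=-\big(2l+\tfrac32\big)\Big(4+\frac1{l+1}\Big)\CT\big(\zeta^{l+1}\vartheta v\big)
=-\frac{(4l+3)(4l+5)}{4(l+1)}\,\dot\theta_1\,q_{l+1}.
\end{align*}
So all $q_l$ vanish. At $\tau=0$ this says that in $\bar\Lambda$
$$[z^{3l+2}]\Big(1+\frac{u_3}{u_2}z+\frac{u_4}{u_2}z^2+\cdots\Big)^{-2l-3/2}=0 .$$
This equation expresses $u_{3l+4}$ through $u_2^{\pm1},u_3,\dots,u_{3l+3}$.

Thus \eqref{eqgraded} is spanned by the elements
$u_0^{-r}u_2^{c}\,u_{\sigma_1+2}u_{\sigma_2+2}\cdots d\tau/\tau$, where
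$\sigma$ is a partition with no part congruent to $2$ modulo $3$. The degree
determines $c$, and \eqref{eqexcess} gives $2r+|\sigma|=3k-g+1$. So these
elements correspond to the admissible partitions.
\end{proof}

\begin{proposition}\label{fzbasis}
For each admissible $\sigma$, the functional $R_\sigma$ on $Q$ is the pullback
of a functional $R'_\sigma$ on $Q'$. The $R'_\sigma$ form a basis of $(Q')^*$.
\end{proposition}

\begin{proof}
In the bidegree of $(g,k)$, the residue maps
$\Omega[f_0^{-1},f_1^{-1},f_2^{-1}]$ onto
$$P'=T_0^{-N-k}T_1^k\;\Q[X_2,X_3,\dots],\qquad X_j=T_0^{j-1}T_j/T_1^j .$$
Since $A=1+60t+\cdots$, we may substitute $T=\Psi$ in $P'$ and define
$$R'_\sigma(\omega)=[p^\sigma](\Res\omega)(\Psi).$$
This kills exact forms, multiples of the $\theta_n$ for $n\geq 2$, and forms
with no pole along $f_0=0$. To see that it descends to $Q'$, we must show that
it kills every $\omega\in\Omega[f_0^{-1},f_2^{-1}]$ in our bidegree.

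For an integer $b\ge0$, the form $f_2^b\omega$ has the bidegree of
$(g+3b,k+b)$, and $\sigma$ is admissible for this pair too. For large $b$ the
form lies in $\Omega[f_0^{-1}]$. By the theorem of Pandharipande and Pixton and
Proposition \ref{model},
\begin{equation}\label{eqlargeb}
[p^\sigma](\Res f_2^b\omega)(\Psi)=0\qquad\text{for large }b .
\end{equation}
For $T=\Psi$, the function $f_2$ is a power series in $x$ and the $p_i$ with
constant term $c\neq0$. By the binomial theorem, the left side of
\eqref{eqlargeb} is $c^b$ times a polynomial in $b$. So it also vanishes for
$b=0$.

By Proposition \ref{upper}, it remains to prove that the $R'_\sigma$ are
independent. Set $p_i=0$ for $i>3k-g-1$. It is enough to show that the
differentials of the $X_j(\Psi)$ span the cotangent space at $p=0$. For then
$P'$ surjects onto every finite truncation of the ring of power series in the
remaining $p_i$.

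A tangent vector at $p=0$ changes $T$ by $\alpha A+\beta B$, where $\alpha$ and
$\beta$ are polynomials in $t$ and $\alpha(0)=0$. If it kills all $dX_j$, then
$$\alpha A+\beta B=c_0A+c_1t\,\frac{dA}{dt}$$
for some constants $c_0,c_1$. Comparing coefficients shows that
$$B=(144t-1)A+864t^2\frac{dA}{dt}.$$
The series $A$ diverges, so its logarithmic derivative is not a rational
function. Hence $864t^2\beta=c_1t$, which forces $\beta=0$. Then $\alpha=c_0$,
and so $\alpha=0$.
\end{proof}

\section{Proof of Theorems \ref{exact} and \ref{asym}}\label{secproof}

The snake lemma, applied to $0\to H\to H'\to H''\to0$, gives an exact sequence
$$Z'\longrightarrow Z''\longrightarrow Q\longrightarrow Q'\longrightarrow Q''\longrightarrow0 .$$
By Propositions \ref{model} and \ref{fzbasis}, the image of $(Q')^*$ in
$Q^*=K_g^k$ is $\FZ_g^k$. Therefore
\begin{equation}\label{eqdefect}
\begin{aligned}
\dim K_g^k-\dim\FZ_g^k&=\dim\coker(Z'\to Z''),\\
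a(3k-g-1)-\dim\FZ_g^k&=\dim Q''.
\end{aligned}
\end{equation}
Write the monomials of $H''$ as
\begin{equation}\label{eqmono}
\mu=f_0^{-a}f_1^{-b}f_2^{-c}f_3^{r}\prod_{i\ge4}f_i^{m_i},\qquad a,b,c\ge1 .
\end{equation}
They have $\ex_3\ge6$. So by \eqref{eqexcess}, $Z''$ and $Q''$ vanish when
$5k<2g$. To pass this bound we must construct many elements of $Z'$.

\begin{lemma}\label{triangular}
The space $Q''$ is spanned by the forms $\mu\,df_j$ with $r=0$. The projection
$Z''\to H''\oplus H''$ to the components $(h,h_2)$ is injective.
\end{lemma}

\begin{proof}
For $n\ge3$, the only term of $\theta_n$ with a factor $f_3$ is
$c_{3,n-3}f_3\,df_{n-3}$, and $c_{3,n-3}\ne0$. So $\theta_{j+3}$ can be used to
lower the exponent $r$ in $\mu\,df_j$ whenever $r>0$. Likewise, if
$\sum_{n\ge3}h_n\theta_n=0$, the terms with the highest power of $f_3$ show
that all $h_n$ vanish.
\end{proof}

\begin{lemma}\label{leading}
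We have
$$\chi\equiv f_0\Big(\frac{f_4}{f_2}-\frac54\frac{f_3^2}{f_2^2}\Big)\pmod{\fm^2},
\qquad\rho\equiv\frac{3f_3}{2f_2}\pmod\fm .$$
For $i\ge2$, the series $\xi f_i$ is congruent modulo $\fm$ to a nonzero
multiple of $(f_3/f_2)^{i-1}$ plus terms of lower degree in $f_3$.
\end{lemma}

\begin{proof}
By homogeneity we may set $f_2=1$. We have
$$\theta_2=2\,df_0+\tfrac13f_1df_1+\tfrac47f_0df_2,\qquad
\theta_3=3f_3df_0+\tfrac37f_1df_2+\tfrac6{11}f_0df_3 ,$$
and modulo $\fm$,
$$\theta_4\equiv4f_4df_0-\tfrac13f_3df_1+\tfrac27df_2,\qquad
\theta_5\equiv5f_5df_0-\tfrac23f_4df_1+\tfrac17f_3df_2+\tfrac4{11}df_3 .$$
Hence $\xi f_2\equiv\frac76f_3$ and
$\xi f_3\equiv\frac{11}6f_4-\frac{11}{24}f_3^2$ modulo $\fm$, and
$\xi f_0\equiv-\frac16f_1-\frac13f_0f_3$ modulo $\fm^2$. Substituting in
$\theta_3$ gives the formula for $\chi$. Also $\eta f_0\equiv\frac12$ modulo
$\fm$, which gives $\rho$.

Since $\ex_2(\xi f_i)=i-1$, the degree of $\xi f_i$ in $f_3$ is at most $i-1$
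modulo $\fm$. Modulo $\fm$ and $f_4,f_5,\dots$, the equation
$\theta_{i+2}(\xi)=0$ becomes
$$c_{2i}\,\xi f_i+c_{3,i-1}f_3\,\xi f_{i-1}=0 .$$
Both constants are nonzero for $i\ge2$, and $\xi f_1=1$. The last assertion
follows by induction.
\end{proof}

For a monomial \eqref{eqmono}, let $j(\mu)$ be the maximum of $c+5$ and all
indices $i$ with $m_i>0$.

\begin{proposition}\label{cycles}
The dimension of $\coker(Z'\to Z'')$ is at most the number of monomials $\mu$
in the bidegree of $h$ with $r\le3$, plus the number in the bidegree of $h_2$
with $r\le j(\mu)+1$.
\end{proposition}

\begin{proof}
For $y\in H'$, put
$$h=\chi^2y,\qquad h_3=\chi\,\xi y+2y\,\xi\chi .$$
The form $dh-h_3\theta_3$ vanishes on $\xi$. Expanding it in the basis
\eqref{eqbasis} gives an element $(h,h_2,h_3,\dots)$ of $Z'$, provided $y$ has
the appropriate bidegree. Its second component is
\begin{equation}\label{eqh2}
h_2=\eta h-\rho h_3=\sum_{i\ge0}G_i\frac{\partial y}{\partial f_i}+Gy,
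\end{equation}
where
$$G_i=\chi\,(\chi\,\eta f_i-\rho\,\xi f_i)\in\fm,\qquad G=2(\chi\,\eta\chi-\rho\,\xi\chi).$$
Let $\Gamma(y)$ be the image of $(h,h_2)$ in $H''\oplus H''$. By Lemma
\ref{triangular}, it is enough to bound the codimension of the image of
$\Gamma$ in the relevant graded piece of $H''\oplus H''$.

For a monomial in $H'$ containing $f_0^{-a}f_1^{-b}$, call $\pi=a+b$ its pole
order. Give a monomial in the first summand of $H''\oplus H''$ the
\emph{level} $\pi+\frac52$, and one in the second summand the level $\pi$.
Compare monomials first by level and then by the exponent of $f_3$. We will
show that every monomial not counted in the statement is the unique largest
monomial of some $\Gamma(y)$. This proves the proposition.

\emph{First summand.} Let $r\ge4$ and take $y=\mu f_0^{-2}(f_2/f_3)^4$. By
Lemma \ref{leading}, $\mu$ is the unique largest monomial of $\chi^2y$. Its
level is $\pi(y)+\frac12$. By \eqref{eqh2}, all monomials of $h_2$ have level
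at most $\pi(y)$.

\emph{Second summand.} Let $j=j(\mu)$ and $r\ge j+2$. Take
$$y=\mu\,f_0^{-1}f_j\,(f_2/f_3)^{j+2}.$$
The level of $\mu$ is $\pi(y)-1$. The exponent of $f_2$ in $y$ is
$j+2-c\ge7$, and $j$ is the largest index occurring in $y$. We examine the
monomials of $(h,h_2)$ of level at least $\pi(y)-1$.

Such a monomial of $h$ has the form $y f_0^\alpha f_1^\beta f_2^\gamma M$,
where $M$ is a monomial in $f_3,f_4,\dots$, and $\alpha,\beta\ge0$,
$\alpha+\beta\le3$. We have $\ex_3(\chi^2)=-2$ and $\ex_3(M)\ge0$. Hence
$$\gamma\ge2-3\alpha-2\beta\ge-7 .$$
So the monomial lies in $H$ and vanishes in $H''$.

Next consider such a monomial in $Gy$, or in $G_i\,\partial y/\partial f_i$
with $i\le3$. It has the same form, except that now $\alpha,\beta\ge-1$,
$\alpha+\beta\le1$, and $M$ may contain $f_3^{-1}$. We still have
$\ex_3(M)\ge0$. The operator \eqref{eqh2} raises $\ex_3$ by
$\ex_3(\chi^2)-\ex_3(\theta_2)=2$. Hence
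$$\gamma\ge-2-3\alpha-2\beta\ge-6,$$
and this monomial also vanishes in $H''$.

There remain the terms $G_i\,\partial y/\partial f_i$ with $4\le i\le j$. They
have level at most $\pi(y)-1$, and only $G_i$ modulo $\fm^2$ contributes at
that level. We have $G_i\equiv-\chi\rho\,\xi f_i$ modulo $\fm^2$. By Lemma
\ref{leading}, this is a nonzero multiple of $f_0(f_3/f_2)^{i+2}$ plus terms of
lower degree in $f_3$. So the unique largest monomial comes from $i=j$, and it
is $\mu$.
\end{proof}

We now count. Assume $2k\le g-2$ and put $s=7k-3g+7$. For a monomial
\eqref{eqmono}, let $\nu$ be the partition having $m_i$ parts equal to $i-4$
for each $i\ge5$. Then
$$\ex_4(\mu)=4a+3b+2c-r+|\nu| .$$
By \eqref{eqexcess}, $\ex_4$ equals $s-j$ for the coefficient of $df_j$, it
equals $s-4$ for $h$, and it equals $s+2$ for $h_2$. So the monomials in Lemma
\ref{triangular} and Proposition \ref{cycles} fall into four classes.
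\begin{enumerate}
\item[i)] Forms $\mu\,df_j$ with $r=0$. Here $|\nu|\le s-9$.
\item[ii)] Monomials in the bidegree of $h$ with $r\le3$. Here
$|\nu|\le s-10$.
\item[iii)] Monomials in the bidegree of $h_2$ with $r\le c+6$. Here
$|\nu|\le s+1-c\le s$.
\item[iv)] Monomials in the bidegree of $h_2$ with $r\le i+1$, where $i>c+5$ is
the largest index in $\mu$. Removing the part $i-4$ from $\nu$ leaves a
partition of size at most $s-2$.
\end{enumerate}

If $7k\le3g-8$, then $s<0$ and all four classes are empty. By
\eqref{eqdefect}, the $R_\sigma$ form a basis of $K_g^k$. The kernel of
$S_k\to R^k(\sM_g)$ lies between $\FZ_g^k$ and $K_g^k$, so it equals both. This
proves Theorem \ref{exact}.

In general, the values of $\ex_2$ and of the degree show that $a,b,c,r$ and all
indices that occur are $O(g)$. An element of each class is determined by at
most five of these numbers together with a partition, since the degree then
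determines $m_4$. The size of this partition is fixed by those numbers and is
at most $s$. So each class has $O(g^5p(s))$ elements. This proves the first
assertion of Theorem \ref{asym}.

For the second assertion we may assume $s\ge0$. Then $n=3k-g-1$ satisfies
$2g/7-4\le n\le g/2$. If $k\le(7/15-\epsilon)g$, we also have
$$\frac{2n}3-s=\frac{7g}3-5k-\frac{23}3\ge5\epsilon g-8 .$$
We use the classical bound $\log p(s)\le\pi\sqrt{2s/3}$. By a theorem of
Erd\H{o}s \cite{Er}, the number of partitions of $n$ into parts from a set of
density $\varrho>0$ and greatest common divisor $1$ has logarithm asymptotic to
$\pi\sqrt{2\varrho n/3}$. For $a(n)$ we have $\varrho=2/3$. Hence
$g^5p(s)/a(n)=O_\epsilon(e^{-\delta\sqrt g})$ for some $\delta>0$. This
completes the proof of Theorem \ref{asym}.

\section{Proof of Theorem \ref{positive}}

Let $\bL=(L_1,L_2,\dots)$ be a finitely supported sequence of nonnegative
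integers. Put $|\bL|=\sum_iiL_i$ and $\bL!=\prod_iL_i!$. In variables
$\mathbf s=(s_1,s_2,\dots)$, define
$$U_r=\sum_\bL\frac{(-\mathbf s)^\bL}{\bL!\,(2|\bL|+2r-1)!!},\qquad r\ge0 .$$
The constants of \cite{LX2} are given by
$$\sum_\bL\gamma_\bL\mathbf s^\bL=\frac1{U_0},\qquad
\sum_\bL\beta_\bL\mathbf s^\bL=\frac1{U_1},\qquad
\sum_\bL C_\bL\mathbf s^\bL=-\frac{U_0}{U_1},$$
$$D_{g,\bL}=-\frac1{\bL!}+\frac{2g-1}{2(g-2)}
\sum_{\substack{\bL'+\bL''=\bL\\ \bL'\ne0}}C_{\bL'}\frac{(2|\bL'|+1)!!}{\bL''!}.$$

We have $\partial U_r/\partial s_i=-U_{r+i}$. Therefore
$$U_r=\Big(2r+1+2\sum_iis_i\frac{\partial}{\partial s_i}\Big)U_{r+1}
=(2r+1)U_{r+1}-2\sum_iis_iU_{r+1+i}.$$
So the ratios $W_r=U_{r+1}/U_r$ satisfy
\begin{equation}\label{eqfraction}
W_r=\Big(2r+1-2\sum_{i\ge1}is_iW_{r+1}\cdots W_{r+i}\Big)^{-1}.
\end{equation}
Expand the right side as a geometric series. Induction on the total degree in
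$\mathbf s$, for all $r$ at once, shows that every coefficient of $W_r$ is
positive.

Since $\partial(-\log U_r)/\partial s_i=W_r\cdots W_{r+i-1}$, all nonconstant
coefficients of $-\log U_r$ are positive. Exponentiating gives $\gamma_\bL>0$
and $\beta_\bL>0$. By \eqref{eqfraction},
$$\sum_\bL C_\bL\mathbf s^\bL=-1+2\sum_{i\ge1}is_iW_1\cdots W_i .$$
So $C_\bL>0$ for $\bL\ne0$, and the coefficient of $s_i$ is $2i/(2i+1)!!$. In
the formula for $D_{g,\bL}$, keep only the terms in which $\mathbf s^{\bL'}$ is
a single variable. For $\bL\neq0$ and $g\ge3$ this gives
$$\bL!\,D_{g,\bL}\ge\frac{2g-1}{g-2}|\bL|-1>0 ,$$
and Theorem \ref{positive} is proved.

\end{document}
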